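\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\varepsilon}

\title{A Deterministic Trackless $k$-Server Algorithm Is $\mathrm{poly}(k)$-Competitive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An online $k$-server algorithm is \emph{trackless} if all it learns about a request is its distance from each of the algorithm's servers. It therefore cannot recognize a point that it has left. Huang recently showed that the randomized \textsc{Harmonic} algorithm, which is trackless, is $2k^4$-competitive. To our knowledge, no deterministic trackless algorithm was known to be competitive on general metrics for any $k\ge3$. We give one that is $O(k^{12})$-competitive on every metric space. The algorithm maintains a tree on its own servers and temporarily holds some of them in place as reference points. The analysis assigns the adversary's servers, non-injectively, to nodes of this tree and evaluates a network potential on the resulting counts.
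\end{abstract}

\section{Introduction}
In the $k$-server problem, requests arrive one at a time in a metric space $(V,d)$, and each must be served by moving one of $k$ servers to it~\cite{MMS90}. An online algorithm does not know the future, and its total movement is compared with the offline optimum. The best deterministic competitive ratio is now known to be $k$, attained by the work function algorithm~\cite{KP95,CKZ26}.

That algorithm needs the distances from each new request to earlier requests, including points where it no longer has a server. Many simple algorithms do without this information. Bein and Larmore~\cite{BL00} call an algorithm \emph{trackless} if it is told only the distances from the request to its own servers. It may remember these numbers, but it has no names for points. This is the natural model when only the servers can measure distances. It contains LRU and FIFO for paging, the \textsc{Balance} algorithm, and \textsc{Harmonic}.

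With randomization, trackless algorithms can do well. \textsc{Harmonic} was long known to be competitive~\cite{RS94,BG00}, and Huang~\cite{Hua26} has proved that its ratio is at most $2k^4$. Much less is known without randomization. For two servers, the balancing rule of Irani and Rubinfeld is $10$-competitive~\cite{IR91}; see also~\cite{CL91a}. For $k\ge3$, we know of no deterministic trackless algorithm with any finite competitive ratio on general metrics. The general derandomization of~\cite{BBKTW94} does not provide one, because it compares the current configuration with configurations on past requests, whose distances are hidden.

We show that such an algorithm exists for every $k$, and that its ratio can be polynomial.

\begin{theorem}\label{thm:main}
There is a deterministic trackless $k$-server algorithm that is $O(k^{12})$-competitive on every metric space.
\end{theorem}

Our potential resembles Huang's. He assigns one configuration non-injectively to the nodes of a small network determined by the other. On the resulting counts he evaluates the cost of the imbalance flow plus a correction, and he accounts separately for the error of the assignment. Our analysis differs in two ways. First, the network is built on the \emph{online} servers, so the algorithm can act on it, and it is the adversary's servers that are assigned. Second, the network is a tree and the flow cost is linear rather than quadratic. The count potential is then the classical one for Double Coverage~\cite{CL91b,CDRS93}. Unlike the quadratic energy, it never increases when two branches merge.

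The difficulty is to build the tree without recognizing points. When a vacated point is requested again, it must rejoin the cluster that it left. We therefore give each cluster a ball, centered at an online server, that contains its former members. Moving the center can double the necessary radius, so we forbid the last server near the center to leave. This is harmless while the adversary also has a server there. A timer limits the damage when it does not. Finally, a ball can become too large only if the adversary moves, and this movement pays for discarding it.

\paragraph{Organization.} Section~\ref{sec:prelim} fixes the model, and Section~\ref{sec:warmup} treats a known tree. Section~\ref{sec:alg} defines the algorithm and proves its geometric properties. Section~\ref{sec:analysis} bounds its cost. A matching argument is deferred to the appendix.

\subsection{Related Work}
Bein and Larmore~\cite{BL00} prove a lower bound of $23/11$ for deterministic trackless algorithms with two servers, so the restriction does increase the competitive ratio. \textsc{Balance} is $k$-competitive on spaces with $k+1$ points~\cite{MMS90}. Larmore and Oravec~\cite{LO06} survey further simple algorithms. The recent polylogarithmic randomized algorithms~\cite{OAI26,CC26} use the metric beyond the current server positions.

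Several of our ingredients have precedents. Dynamic tree embeddings with resets appear in~\cite{BCLLM18}, and cluster fusion in~\cite{Lee18}. Merging balls of growing radius is familiar from incremental clustering~\cite{CCFM04}. Holding a server at a request, as a guess of the adversary's position, is used for weighted servers in~\cite{FR94}. Here the held server serves as a measuring device.

\section{Preliminaries}\label{sec:prelim}
Assume $k\ge2$. We use the definition of tracklessness in~\cite{BL00,LO06}. The algorithm initially knows the distances between its servers. In round $t$ it receives the $k$ distances from the request $r_t$ to its servers and names a server to move to $r_t$. It is $\rho$-competitive if its cost is at most $\rho\,\OPT$ plus a constant depending only on $k$ and the initial configuration $X_0$.

\paragraph{Uncovered Requests and a Lazy Adversary.}
Our algorithm ignores any request at distance zero from one of its servers. Deleting these requests does not increase the optimum, so we assume there are none. Fix an optimal schedule starting from $X_0$, called the \emph{adversary}. We may assume that in each round one designated adversary server moves directly to the request, possibly by distance zero, while the others stay.

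Let $X_t,Y_t$ be the online and adversary configurations after round $t$, and let $\beta_t$ be the adversary's cost up to then. If the adversary server used in round $t$ was last used in round $s$ (with $s=0$ if never), put $b_t=\beta_t-\beta_s$. The intervals $(s,t]$ of any one server are disjoint, so
\begin{equation}\label{eq:b}
\sum_t b_t\le k\,\OPT.
\end{equation}

\paragraph{Assigning Requests to the Adversary.}
Many short steps cannot add up to a long trip unless the adversary moves.

\begin{lemma}[Short Steps]\label{lem:short}
Let $1\le s\le t$, and let $z_0,\dots,z_n$ be points of $X_{s-1}\cup\{r_s,\dots,r_t\}$ with $d(z_{i-1},z_i)\le\delta$ for all $i$. Then $d(z_0,z_n)\le2k\delta+\beta_t-\beta_s$.
\end{lemma}
\begin{proof}
Group the requests by the adversary server that serves them, and make each point of $X_{s-1}$ its own group. There are at most $2k$ groups, and their diameters sum to at most $\beta_t-\beta_s$. Starting from $z_0$, repeatedly jump to the last $z_i$ in the current group and then, unless $i=n$, step to $z_{i+1}$. No group is entered twice.
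\end{proof}

\section{Warmup: Double Coverage and Anonymous Holes}\label{sec:warmup}
Place $k$ servers and $k$ adversary \emph{tokens} on a metric tree. Let $M$ be the minimum cost of a matching between them, and let $S$ be the sum of the distances over all pairs of servers. If an edge point has $x$ servers and $y$ tokens on one side, then
\[
kM+S=\int\bigl(k|x-y|+x(k-x)\bigr),
\]
where the integral is over the tree. The first term is the cost of the imbalance flow, and the second is the correction.

Suppose some servers, the \emph{movers}, travel toward a point $r$ at unit speed. A point is \emph{behind} a mover if its path to $r$ contains that mover. The points behind no mover form the \emph{front}. The next lemma is the usual Double Coverage estimate~\cite{CL91b}, stated so as to allow stationary servers in the front.

\begin{lemma}[Double Coverage]\label{lem:dc}
Suppose there are $m$ movers, none behind another and none located at a branching point, a token, or another server. Then $kM+S$ changes at rate at most $2k-m$. If the front contains more tokens than servers, then $m\ge1$ and the rate is at most $-m$.
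\end{lemma}
\begin{proof}
Let mover $i$ have $x_i$ servers (including itself) and $y_i$ tokens behind it. It moves away from $x_i-1$ servers and toward $k-x_i$. Hence $S$ changes at rate $\sum_i(2x_i-k-1)\le2k-m(k+1)$. Mover $i$ changes $M$ at rate $-1$ if $x_i>y_i$, and at rate $+1$ otherwise. This gives the first bound. Under the additional hypothesis $\sum_ix_i>\sum_iy_i$, so some mover has $x_i>y_i$. Then $M$ changes at rate at most $m-2$, which gives the second bound.
\end{proof}

\paragraph{Holes Need No Names.}
Now let the tokens be at leaves, all at the same depth. If a token lies in a branch with no server, only the node where that branch attaches affects $M$. Moving the token to any other leaf below that node does not increase $M$. Thus the algorithm need not recognize a vacated point. It only has to place the point below the same node when it is requested again.

In a general metric this is hard, because the points that connected it to its cluster may have been vacated too. A ball around a remaining server can remember the cluster's extent. But if the center keeps changing, the ball keeps expanding and capturing new points, and $k$ captures can multiply its radius by $2^k$. Our algorithm prevents this by restricting how centers move.

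\section{The Algorithm and Its Motivation}\label{sec:alg}
We first give the full definition and then prove its properties. Set
\[
\eps=\frac1{8k},\qquad \tau=2^{11}k^4,\qquad N=6k^3\tau,\qquad \theta_j=\tau^j\quad(j\in\mathbb Z).
\]

\paragraph{The Hierarchy.}
A \emph{site} is an online server or the current request. There are $k$ sites between rounds and $k+1$ during a round. A trackless algorithm knows all distances between sites, and ours uses no others.

For every level $j$, the sites are partitioned into \emph{clusters}, and each partition refines the one above it. A cluster $C$ has a \emph{center} $c(C)$, which is one of its sites, and carries $w(C)\ge0$ \emph{marks}. It is \emph{closed} if it has no marks and \emph{open} otherwise. An open cluster has a \emph{timer}, and its child containing its center is its \emph{anchor}. For a level-$j$ cluster, define its radius and the \emph{slack} of a point $p\in V$ by
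\[
R(C)=\begin{cases}2\theta_j&\text{if $C$ is closed},\\ 8\,w(C)^2\theta_j&\text{if $C$ is open},\end{cases}
\qquad \sigma_C(p)=R(C)-d(p,c(C)).
\]
Initially, choose $j_0$ with $\eps\theta_{j_0}\ge\operatorname{diam}(X_0)$. Each level $j\ge j_0$ has one cluster, the lower levels consist of singletons, and all clusters are closed.

\paragraph{The Tree.}
The hierarchy defines a metric tree, with distance $d_T$. Its points are pairs $(a,h)$ of a site and a height $h\ge0$, where $(a,h)$ and $(a',h)$ are identified if $a,a'$ share a level-$j$ cluster with $\theta_j\le h$. Sites are the leaves, and a level-$j$ cluster is a node at height $\theta_j$. The subtree of a node includes the node itself. The algorithm keeps $k$ \emph{virtual servers} on this tree, initially one at each leaf. When clusters merge, each virtual server keeps its pair $(a,h)$.

To \emph{shatter} a level-$j$ cluster $C$, replace it and all its descendants by closed singleton clusters. Its parent keeps the same sites. All virtual servers at points $(a,h)$ with $a\in C$ and $h<\theta_{j+1}$ move to one common leaf of $C$. This leaf is the center of the parent if that center lies in $C$, and is arbitrary otherwise.

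\paragraph{A Round.}
On a request $r$, perform four steps.
\begin{enumerate}
\item \textbf{Merge.} Say that $r$ \emph{touches} $C$ if $\sigma_C(r)\ge0$ at the start of the round. At each level $j$, unite $r$ and all touched clusters into one cluster $U$.
\begin{enumerate}
\item If an open cluster is touched, $U$ inherits the center and timer of a touched cluster with the most marks, and it carries the marks of all touched clusters. If $r$ is within $\eps\theta_j$ of this center, move the center to $r$.
\item Otherwise $U$ has center $r$. If $\operatorname{diam}(U)>\eps\theta_j$, open $U$ by giving it one mark and a timer at zero.
\end{enumerate}
\item \textbf{Grow.} Give one more mark to each open level-$j$ cluster that contains $r$ with slack below $7\theta_j$, or contains any site with slack below $3\theta_j$. Then shatter every cluster with more than $2k$ marks.
\item \textbf{Serve virtually.} A virtual server is \emph{confined} by an open cluster if it is at the node of the anchor, it is the only virtual server in the anchor's subtree, and $r$ is outside that subtree. Other virtual servers are \emph{free}. Each free server with no other free server on its path to $r$ moves toward $r$ at unit speed, with ties between coincident servers broken by index. A cluster's timer runs at unit rate while it confines a server. A level-$j$ cluster is shattered when its timer reaches $N\theta_j$. Stop when a virtual server is at $r$.
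\item \textbf{Move.} For each online server $a$, let $\Lambda_a$ be the minimum $d_T$-cost of matching the virtual servers to the $k$ sites other than $a$. Choose $a$ minimizing $d_T(a,r)+\Lambda_a$, move it to $r$, and delete its old site. If that site was the center of a surviving cluster, replace it by another site of the cluster, chosen in the anchor if the cluster is open.
\end{enumerate}

Section~\ref{sec:inv} shows that these steps are well defined. Section~\ref{sec:slack} shows that balls remember vacated points, and Section~\ref{sec:overflow} shows that they rarely grow too large.

\subsection{The Invariants}\label{sec:inv}
The \emph{private branch} of a site is the part of the tree lying above that site and no other. Let $\Lambda$ be the minimum $d_T$-cost of matching the virtual servers to the online servers. The following fact is proved in Appendix~\ref{app:move}.

\begin{lemma}[The Real Move]\label{lem:move}
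The server $a$ chosen in Step~4 has no virtual server on its private branch, and the step decreases $\Lambda$ by at least $d_T(a,r)$.
\end{lemma}

\begin{lemma}[Invariants]\label{lem:inv}
The algorithm is well defined and has the following properties, where $j$ is the level of the cluster in question.
\begin{enumerate}
\item[(i)] Closed clusters have diameter at most $\eps\theta_j$. Between rounds, open clusters have at most $2k$ marks and their sites have slack at least $2\theta_j$.
\item[(ii)] After Step~2, every cluster has diameter at most $64k^2\theta_j$.
\item[(iii)] The subtree of the anchor of an open cluster contains a virtual server, except possibly before the end of Step~3 in a round whose request is the cluster's center.
\item[(iv)] Step~4 moves a center by at most $\eps\theta_j$, and by at most $\eps\theta_j/(4k)$ if the cluster is open.
\end{enumerate}
\end{lemma}
\begin{proof}
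We use induction over rounds. At the start of a round, every site has slack at least $\theta_j$ in its level-$j$ cluster, and every level-$j$ radius is at most $32k^2\theta_j\le\theta_{j+1}$. Hence if $r$ touches a cluster, it touches its parent, and Step~1 keeps the partitions nested. At all sufficiently low levels $r$ touches nothing. At all sufficiently high levels it joins the single closed cluster, which stays closed. So only finitely many clusters are ever open.

Consider two touched open clusters $C_1,C_2$ with $w(C_1)\ge w(C_2)$ and radii $R_1,R_2$. Their centers are within $R_1+R_2$ of each other. The merged cluster $U$, centered at $c(C_1)$, has radius at least $R_1+3R_2$. Thus every point $p$ satisfies
\begin{equation}\label{eq:merge}
\sigma_U(p)\ge\max\{\sigma_{C_1}(p),\sigma_{C_2}(p)\}+\theta_j.
\end{equation}
Several open clusters are handled by applying this repeatedly, in decreasing order of their numbers of marks.

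After Step~1, in an open cluster, $r$ therefore has slack at least $0$ and sites from open clusters have slack at least $\theta_j$. Sites from touched closed clusters are within $(2+\eps)\theta_j$ of $r$, so they have slack at least $-3\theta_j$. A mark in Step~2 increases the radius by at least $24\theta_j$. Consequently, after the marks are given,
\begin{equation}\label{eq:grown}
\sigma_C(r)\ge7\theta_j\ \text{ if }r\in C,\qquad \sigma_C(a)\ge3\theta_j\ \text{ for all }a\in C
\end{equation}
in every open cluster $C$. Surviving clusters have radius at most $32k^2\theta_j$, which proves (ii).

For (iii), an inherited anchor only grows in Step~1. Confinement keeps its last virtual server inside during Step~3. If the anchor is shattered, its virtual servers are placed at the center. Shattering a lower cluster keeps them inside the anchor. If the center is $r$, a virtual server arrives there by the end of Step~3.

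Step~3 terminates. It can shatter only finitely many clusters. Between shatterings, either some server approaches $r$ at unit speed or some timer runs, and no server moves away from $r$.

By Lemma~\ref{lem:move} and (iii), no anchor lies on the deleted private branch, so a new center can be chosen as required. An anchor has diameter at most $64k^2\theta_{j-1}=\eps\theta_j/(4k)$. This proves (iv), which together with \eqref{eq:grown} restores (i).
\end{proof}

\subsection{Balls Remember Their Points}\label{sec:slack}
A center may make arbitrarily many small moves, and the algorithm does not enlarge the radius to compensate. Lemma~\ref{lem:short} shows that it need not.

The \emph{successor} of a cluster at a later moment is the cluster that it has become through merges. It has no successor once it is deleted or destroyed by shattering. When a closed cluster joins an open one, we regard Step~1 and the marking in Step~2 as a single operation.

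\begin{lemma}[Slack Stability]\label{lem:slack}
Let $C$ be a level-$j$ cluster at some moment of round $s$, and let $C'$ be its successor at a later moment of round $t$. For every point $p$,
\[
\sigma_{C'}(p)\ge\sigma_C(p)-\theta_j/4-(\beta_t-\beta_s).
\]
\end{lemma}
\begin{proof}
Every change along the way is of one of two kinds. A \emph{hop} keeps the radius and moves the center by at most $\eps\theta_j$. This covers moving the center in Step~1(a), forming a closed union in Step~1(b), and Step~4. A \emph{boost} increases every point's slack by at least $\theta_j$. Adding a mark to an open cluster is a boost, and so is merging open clusters, by~\eqref{eq:merge}. A closed cluster becoming part of an open one is also a boost, since its old center had slack $2\theta_j$ and by~\eqref{eq:grown} now has slack at least $3\theta_j$.

By Lemma~\ref{lem:short}, a run of hops from round $u$ to round $v$ displaces the center by at most $2k\eps\theta_j+\beta_v-\beta_u=\theta_j/4+\beta_v-\beta_u$. The terms $\beta_v-\beta_u$ of the maximal runs sum to at most $\beta_t-\beta_s$. Every run except the first is preceded by a boost, which pays for its term $\theta_j/4$.
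\end{proof}

\subsection{Large Balls Are Paid for by the Adversary}\label{sec:overflow}
Shattering in Step~2 keeps the radii polynomially bounded. We now show that it happens rarely.

\begin{lemma}[Overflow Bound]\label{lem:overflow}
The sum of $\theta_j$ over all clusters shattered in Step~2 for having more than $2k$ marks is at most $320k^4\,\OPT$.
\end{lemma}
\begin{proof}
Put $\eta_j=\eps\theta_j/8=\theta_j/(64k)$. Round $t$ belongs to the level-$j$ \emph{epoch} $\lfloor\beta_t/\eta_j\rfloor$. Thus $\beta_t-\beta_s<\eta_j$ for any two rounds of one epoch.

\begin{claim}\label{clm:marks}
A level-$j$ cluster carries at most $2k$ marks created in any one epoch.
\end{claim}
\begin{proof}
Call a mark a \emph{request mark} if it opens a cluster or is given because $\sigma(r)<7\theta_j$. Every other mark is given because an online server has slack below $3\theta_j$, and we attribute it to that server. We count only marks that reach the given cluster, so all successors used below exist.

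After a request mark in round $s$, the point $r_s$ has slack at least $8\theta_j$. Suppose the same adversary server serves a later request $r_t$ in the epoch. By Lemma~\ref{lem:slack}, $r_t$ has slack at least $8\theta_j-\theta_j/4-2\eta_j>7\theta_j$ in the successor. It therefore joins this open cluster and creates no request mark. So there are at most $k$ request marks.

A site that enters an open cluster, as the request or from a closed cluster, is within $(2+\eps)\theta_j$ of that round's request. It triggers no mark of the second kind in that round, because such a mark requires the request to have slack at least $7\theta_j$. By~\eqref{eq:grown}, it then has slack above $4\theta_j$. By Lemma~\ref{lem:slack}, its slack stays above $3\theta_j$ for the rest of the epoch. Marks of the second kind are thus attributed only to the at most $k$ sites present before the epoch. After such a mark the site has slack at least $21\theta_j$, so it causes no second one.
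\end{proof}

Call an epoch \emph{active} if a level-$j$ mark is created in it and some round belongs to a later epoch.

\begin{claim}\label{clm:active}
The sum of $\eta_j$ over all levels $j$ and their active epochs is at most $5k^2\,\OPT$.
\end{claim}
\begin{proof}
Whenever a level-$j$ mark is created, two sites are at a distance in $(\eps\theta_j,33k^4\theta_j]$. For an opening mark, the cluster's diameter lies in $(\eps\theta_j,5\theta_j]$. For any other mark, the offending site is at a distance between $R-7\theta_j$ and $R+3\theta_j$ from the center. Here $8\theta_j\le R\le32k^4\theta_j$, since Step~1 unites at most $2k^2$ marks.

If epoch $0$ is active, then $\eta_j\le\OPT$. These epochs contribute at most $2\,\OPT$ in total.

Now let $e\ge1$ be active, with a mark created in round $t$. For each $\beta\in[(e-1)\eta_j,e\eta_j)$, let $s=s(\beta)$ be the round with $\beta_{s-1}\le\beta<\beta_s$. Then $s\le t$ and $\beta_t-\beta_s<2\eta_j$. Each site of round $t$ either belongs to $X_{s-1}$ or is one of $r_s,\dots,r_t$. In the latter case it is within $2\eta_j$ of a point of $Y_s$. Hence two points of $X_{s-1}\cup Y_s$ are at a distance in
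\[
[\eps\theta_j/2,\ 34k^4\theta_j].
\]
The endpoints have ratio less than $\tau^2$, so a given distance lies in this range for at most two levels. There are at most $2k^2$ pairs of points. Each $\beta\in[0,\OPT)$ thus lies in the intervals of at most $4k^2$ active epochs. Integrating over $\beta$ bounds their contribution by $4k^2\,\OPT$.
\end{proof}

By Claim~\ref{clm:marks}, a cluster with more than $2k$ marks carries one from an earlier epoch, which is active. Charge its shattering to the cluster that held this mark at the end of that epoch. There were at most $k$ clusters at that level and time. Each is charged at most once, because its marks stay together until they are destroyed. The sum in the lemma is therefore at most $k\cdot64k\cdot5k^2\,\OPT$.
\end{proof}

\section{Competitive Analysis}\label{sec:analysis}
Assign each adversary server a \emph{home}, which is a leaf or a cluster of the current tree. Several servers may have the same home. Represent each by a token attached to its home through a separate path, whose length is the height of the home. Initially, each home is the corresponding leaf of $X_0$. Homes follow merges and otherwise change as follows.
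\begin{itemize}
\item After Step~1, the adversary server serving $r$ takes the leaf $r$ as its home. It keeps this home for the entire round.
\item When a cluster is shattered, all other homes in its subtree move to its parent.
\item In Step~4, homes on the deleted private branch move to the node where that branch was attached.
\end{itemize}
Let $M$ and $S$ be as in Section~\ref{sec:warmup}, for the virtual servers and these tokens. Our potential is
\[
\Psi=2(kM+S)+\Lambda\ge0.
\]
Its initial value $\Psi_0$ is at most $2k^2\theta_{j_0}$. We bound its changes in turn.

\begin{lemma}[Adversary Movement]\label{lem:adv}
In round $t$, Step~1 and the move of a home to $r_t$ increase $\Psi$ by at most $4k\tau b_t$.
\end{lemma}
\begin{proof}
Merging increases no tree distance, and adding a leaf changes none. It remains to move the token of the adversary server $y$ that serves $r_t$. Let $p$ be its previous position, reached in round $s$.

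Consider a level-$j$ cluster $C$ whose subtree contains the home of $y$ at the start of round $t$. A home never moves to a lower level between two uses of its server. So $C$ is the successor of a cluster that contained the site $p$ with slack at least $\theta_j(2-\eps)$ in round $s$, after any shattering in that round, or initially if $s=0$. Lemma~\ref{lem:slack} and $d(p,r_t)\le\beta_t-\beta_{t-1}$ give
\[
\sigma_C(r_t)\ge(2-\eps)\theta_j-\theta_j/4-b_t.
\]
Thus $r_t$ touches $C$ whenever $\theta_j\ge b_t$.

If the home is itself a cluster with $\theta_j\ge b_t$, then $r_t$ lies below it after Step~1. Moving the token to $r_t$ then increases its distance to no virtual server. Otherwise $b_t>0$, since a leaf home with $b_t=0$ would make the request covered. Take the least $j$ with $\theta_j\ge b_t$. The token and $r_t$ lie below the same level-$j$ node, so $M$ increases by at most $2\theta_j\le2\tau b_t$.
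\end{proof}

\begin{lemma}[Shattering]\label{lem:shatter}
Shattering a level-$j$ cluster increases $\Psi$ by at most $6k^2\tau\theta_j$.
\end{lemma}
\begin{proof}
Every affected leaf, token, and virtual server stays below the parent, whose height is $\theta_{j+1}$. So each distance increases by at most $2\theta_{j+1}$. The distances in $\Psi$ have total coefficient $2k^2+k(k-1)+k=3k^2$.
\end{proof}

\paragraph{Online Movement.}
A confined server does no harm if a token accounts for it. Whenever the center of an open cluster is set to the request, call the adversary server serving that request the cluster's \emph{sponsor}. In a merge, the sponsor is inherited together with the center. If the sponsor later serves a request and the center is not moved to that request, the cluster becomes \emph{unsponsored}. It stays so until its center is next set to a request.

\begin{lemma}[Sponsors]\label{lem:sponsor}
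The home of a cluster's sponsor is the cluster itself or lies in the subtree of its anchor. The total duration of Step~3 during which some unsponsored cluster confines a server is at most $32k^2N\,\OPT$.
\end{lemma}
\begin{proof}
When a sponsor is appointed, its home is the center. Merges preserve the stated property. Shattering the anchor or one of its descendants lifts the home no higher than the cluster itself. The exception in the rule for homes causes no problem, because a sponsor serving the current request is at the center. In Step~4 the anchor survives and keeps the center, so a home inside it stays inside it. This proves the first assertion. In particular, an adversary server sponsors at most one cluster per level.

Suppose a level-$j$ cluster loses its sponsor in round $t$, having acquired it in round $s$. In between, its center moved only in Step~4, by at most $\eps\theta_j/(4k)$ each time. By Lemma~\ref{lem:short}, the center is within $\eps\theta_j/2+\beta_{t-1}-\beta_s$ of $r_s$, and hence within $\eps\theta_j/2+b_t$ of $r_t$. Since Step~1 did not move it to $r_t$, we have $b_t>\eps\theta_j/2$, that is, $\theta_j<16kb_t$.

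Summing over levels, the losses in round $t$ have total $\theta_j$ at most $32kb_t$. After a loss, the cluster can confine a server for at most $N\theta_j$ time before its timer expires. Now apply~\eqref{eq:b}.
\end{proof}

\begin{lemma}[Virtual Service]\label{lem:service}
During the continuous motion in Step~3, $\Psi$ changes at rate at most $4k$. The rate is at most $-1$ when every confining cluster is sponsored.
\end{lemma}
\begin{proof}
Lemma~\ref{lem:dc} applies at all but finitely many instants. With $m$ movers, $\Lambda$ increases at rate at most $m$. So $\Psi$ changes at rate at most $2(2k-m)+m\le4k$.

Now suppose every confining cluster is sponsored. Every free server is behind a mover, so all servers in the front are confined. Consider one of them, at the anchor $A$ of a cluster $C$. The subtree of $A$ contains no mover, and the path from $A$ to $r$ passes through $C$. Hence this subtree and the node $C$ are in the front. By Lemma~\ref{lem:sponsor}, so is the token of the sponsor of $C$.

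Different confined servers yield different tokens. Indeed, their anchors have disjoint subtrees, since each subtree holds only one virtual server. For the same reason, no confining cluster lies in the subtree of another's anchor. The token at $r$ is also in the front, and it differs from all of these. The front therefore has more tokens than servers. Lemma~\ref{lem:dc} bounds the rate by $-2m+m\le-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $L$ be the total duration of Step~3 over all rounds, and let $L'$ be the part during which an unsponsored cluster confines a server. Let $W$ be the sum of $d_T(a,r)$ over all real moves.

At most $k$ timers run at once. So the clusters shattered by their timers have total $\theta_j$ at most $kL/N$. By Lemma~\ref{lem:shatter}, they increase $\Psi$ by at most $6k^3\tau L/N=L$. By Lemma~\ref{lem:service}, the continuous motion increases $\Psi$ by at most $-L+(4k+1)L'$. These two terms in $L$ cancel.

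By Lemma~\ref{lem:move}, Step~4 decreases $\Lambda$ by at least $d_T(a,r)$. It leaves $M$ and $S$ unchanged, because the deleted branch holds no virtual server. Adding Lemmas~\ref{lem:adv}, \ref{lem:overflow} and~\ref{lem:sponsor}, and using $\Psi\ge0$, we obtain
\[
W\le\Psi_0+\bigl(4k^2\tau+6k^2\tau\cdot320k^4+(4k+1)\cdot32k^2N\bigr)\OPT=\Psi_0+O(k^{10})\,\OPT.
\]
Finally, if $j$ is the lowest level at which $a$ and $r$ share a cluster, then $d_T(a,r)=2\theta_j$. Lemma~\ref{lem:inv}(ii) gives $d(a,r)\le64k^2\theta_j=32k^2d_T(a,r)$. The online cost is thus at most $32k^2W\le32k^2\Psi_0+O(k^{12})\,\OPT$.
\end{proof}

\section{Conclusion and Discussion}
The distances seen by \textsc{Harmonic} suffice for a polynomial competitive ratio even without randomization. We do not determine the optimal trackless ratio, which now lies between the general lower bound $k$~\cite{MMS90} and $O(k^{12})$. In our bound, a factor $k^2$ comes from the cluster diameters and $k^4$ from the separation between levels. The remaining $k^6$ pays for overflows and unsponsored anchors. We have not optimized these factors. It would be interesting to know whether ratio $O(k)$ is possible, and whether a balancing rule with one counter per server can be competitive for $k\ge3$.

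\appendix
\section{Proof of Lemma~\ref{lem:move}}\label{app:move}
\begin{proof}
At the start of Step~4, some virtual server $v$ is at $r$. Take a matching of cost $\Lambda$, and let $a_0$ be the online server matched to $v$. Matching $v$ to $r$ instead shows that $d_T(a_0,r)+\Lambda_{a_0}\le\Lambda$. The minimizer $a$ therefore also satisfies $d_T(a,r)+\Lambda_a\le\Lambda$, and $\Lambda_a$ is the new value of $\Lambda$.

Suppose a virtual server $v'$ lies on the private branch of $a$. Let $z$ be the node where this branch attaches, so $d_T(v',z)>0$. By the triangle inequality, some matching of cost $\Lambda_a$ pairs $v$ with $r$. It pairs $v'$ with an online server $a'\ne a$. Choose $a'$ in place of $a$, and match $v'$ to $a$. Since
\begin{align*}
d_T(a,r)&=d_T(a,v')+d_T(v',z)+d_T(z,r),\\
d_T(a',v')&=d_T(a',z)+d_T(z,v'),\\
d_T(a',r)&\le d_T(a',z)+d_T(z,r),
\end{align*}
the objective decreases by at least $2d_T(v',z)>0$. This contradicts the choice of $a$.
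\end{proof}

\end{document}
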